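# Polynomial critical slowing down for $\phi^4_3$

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the spectral gap of the dynamical $\phi^4_3$ model closes at a polynomial rate as the critical point is approached from the high temperature phase, uniformly over large volumes. In particular, the dynamical critical exponent is finite. The best previous lower bound, due to Bauerschmidt and Dagallier [BD24a], is exponentially small in the integrated susceptibility. Our main technical contribution is an inequality that controls the change of an observable under translations by its Dirichlet form. Together with the monotonicity of the dynamics, it excludes long-lived local excitations in equilibrium. We pass from this to the spectral gap by slowly switching off an external field.

## 1 Introduction

We study the rate at which the singular stochastic PDE
$$(\partial_t-\Delta)\Phi=-\Phi^3-(r-\infty)\Phi+\sqrt2\,\xi \tag{1.1}$$
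relaxes to its invariant measure $\nu_{r,N}$, which has formal density
$$d\nu_{r,N}(\phi)\propto\exp\Big(-\int_{\mathbb T_N}\tfrac12|\nabla\phi|^2+\tfrac14\phi^4+\tfrac12(r-\infty)\phi^2\,dx\Big)\prod_{x}d\phi(x).$$
Here $\mathbb T_N=(\mathbb R/N\mathbb Z)^3$ with $N$ dyadic, $\xi$ is space-time white noise, and $\infty$ stands for the mass renormalisation (see Section 2). The parameter $r\in\mathbb R$ plays the role of temperature. Any other positive quartic coupling reduces to this one by scaling.

The construction of $\nu_{r,N}$ goes back to Glimm and Jaffe [GJ73], and the solution theory for (1.1) to Hairer [H14] and Mourrat and Weber [MW17]. The associated semigroup $(\mathcal P^{r,N}_t)_{t\ge0}$ is reversible and exponentially ergodic [HM18, HSc22]. Its *spectral gap* $\lambda_{r,N}>0$ is the largest constant such that
$$\mathrm{Var}(\mathcal P^{r,N}_tF)\le e^{-2\lambda_{r,N}t}\,\mathrm{Var}(F)\qquad\text{for all }t\ge0,\ F\in L^2(\nu_{r,N}).$$
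We define the susceptibility and the critical point by
$$\chi_N(r)=\frac1{N^3}\Big\langle\Big(\int_{\mathbb T_N}\phi\,dx\Big)^2\Big\rangle_{r,N},\qquad \chi(r)=\sup_N\chi_N(r),\qquad r_c=\inf\{r:\chi(r)<\infty\}.$$
It is known that $r_c$ is finite [FSS76, BFS83, CGW22].

Chandra, Gunaratnam, and Weber [CGW22] showed that $\lambda_{r,N}\le e^{-cN^2}$ at low temperature. They asked whether the dynamics has three regimes, as the planar Ising model does: bounded relaxation times at high temperature, exponential ones at low temperature, and polynomial ones at criticality. The high temperature regime was settled by Bauerschmidt and Dagallier [BD24a], who proved a log-Sobolev inequality, uniform in $N$, for every $r>r_c$.

The critical behaviour is much less understood. Dynamical scaling theory [HH77] predicts that the gap vanishes like a power of $r-r_c$. The estimate of [BD24a] has the form
$$\lambda_{r,N}\ge c\exp\Big(-2\int_r^{r_c+1}\chi(r')\,dr'\Big).$$
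This is a power of $r-r_c$ when $\chi$ obeys the mean-field bound, and it leads to polynomial estimates for lattice models in dimensions $\ge5$ [BD24b, BBD24]. In 3D one expects $\chi(r)\approx(r-r_c)^{-1.24}$, and the estimate is then stretched exponentially small. Polynomial bounds are also known for the planar Ising model, by Lubetzky and Sly [LS12], and for hierarchical models [BB20]. We know of no published polynomial bound for a short-range ferromagnet in 3D. See [GPPS25, Section 1.2] for a discussion of this problem and [Hu24] for a conditional result.

Our main result is such a bound for $\phi^4_3$.

**Theorem 1.1.** *There exist $c,C>0$ such that, for every $r\in(r_c,r_c+1]$ and every dyadic $N\ge C(r-r_c)^{-3}$,*
$$\lambda_{r,N}\ge c\,(r-r_c)^{22}.$$
*In the other direction, $\limsup_{N\to\infty}\lambda_{r,N}\le r-r_c$.*

*Proof.* See Section 6. ∎

The lower bound comes from the following comparison between relaxation time and susceptibility.

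**Theorem 1.2.** *There exist $c,X_0>0$ such that the following holds. Let $r\ge r_c$, let $X\ge X_0$ be an integer, and let $N\ge X(\log X)^2$ be dyadic. If $\chi_N(r)\le X$, then $\lambda_{r,N}\ge cX^{-11}$.*

*Proof.* See Section 3.3. ∎

The susceptibility is at most a constant times the square of the correlation length [FFS92]. Hence Theorem 1.2 says that the dynamical critical exponent satisfies $z\le22$. The expected value is close to $2$, and we have not tried to optimise exponents.

**Remark 1.3.** We establish polynomial behaviour as $r\downarrow r_c$, on tori larger than a power of $(r-r_c)^{-1}$. We do not bound $\lambda_{r_c,N}$ itself, which is the form in which the question is posed in [CGW22]. The proof uses the continuous translation symmetry of the field theory, so it does not apply to the Ising model on $\mathbb Z^3$.

The main idea is as follows. Above $r_c$, a very small gap should be caused by a long-lived local excitation. Since translations act continuously, such an excitation can be moved at polynomial cost (Lemma 4.2). It would therefore diffuse, and space-time correlations would spread out. For a monotone reversible dynamics, however, the space-time correlations of increasing observables are bounded by the static ones, so they cannot spread. This is a probabilistic counterpart of the instability of non-constant equilibria for scalar reaction-diffusion equations [CH78, M79].

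This argument concerns only states that are typical in equilibrium, whereas the gap also sees very rare states. We treat those by dominating them with the equilibrium in a strong external field, and then lowering the field in polynomially many steps. The use of monotone couplings to reduce a gap estimate to local relaxation goes back to Holley [Ho85].

To avoid ultraviolet divergences, we run the whole argument for a noisy observation of the field. Its law is the renormalised measure of [BB21, BD24a], which also appears in stochastic localisation [CE22]. By the inequality of Ding, Song, and Sun [DSS23], its Langevin dynamics is monotone and has a globally Lipschitz drift.

### 1.1 Application to the infinite volume measure

**Corollary 1.4.** *Let $r\in(r_c,r_c+1]$ and let $\nu_r$ be a weak limit point of $\nu_{r,N}$ as $N\to\infty$. Let $F(\phi)=f(\phi(g_1),\dots,\phi(g_n))$ with $f\in C^1_b(\mathbb R^n)$ and $g_i\in C_c^\infty(\mathbb R^3)$. Then*
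$$\mathrm{Var}_{\nu_r}(F)\le C(r-r_c)^{-22}\int\|\nabla F\|^2_{L^2(\mathbb R^3)}\,d\nu_r .$$

*Proof.* See Section 6. ∎

### 1.2 Paper organisation

Section 2 introduces the lattice approximation and the noisy field, and lists the results that we take from the literature. In Section 3 we prove Theorem 1.2 conditional on a local relaxation estimate, Proposition 3.3. Section 4 establishes relaxation in equilibrium, and Section 5 upgrades it to Proposition 3.3. In Section 6 we bound the susceptibility and deduce Theorem 1.1. Two static decay estimates are proved in Appendix A.

## 2 The model

### 2.1 Lattice approximation

Let $1/\varepsilon$ be dyadic and let $\Lambda=\mathbb T_N\cap\varepsilon\mathbb Z^3$. We write $\int f=\varepsilon^3\sum_{x\in\Lambda}f_x$. This integral defines the inner product $(f,g)$, the norms $|f|_p$, convolution, and the action of kernels. The identity kernel is $\delta=\varepsilon^{-3}\mathbf 1_{\{0\}}$, and the gradient is $\nabla_xF=\varepsilon^{-3}\partial F/\partial\phi_x$. The distance from $x$ to the origin is $|x|$, and $(\tau_z\phi)_x=\phi_{x+z}$. Fields are ordered pointwise. Norms with respect to a probability measure are denoted $\|\cdot\|_p$.

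The lattice measure is
$$d\nu^\varepsilon_{r,N}(\phi)\propto\exp\Big(-\int\tfrac12\phi(-\Delta^\varepsilon)\phi+\tfrac14\phi^4+\tfrac12(r-\delta m^2_\varepsilon)\phi^2\Big)d\phi,$$
where $\delta m^2_\varepsilon=3C_\varepsilon(0)-6\int C_\varepsilon^3$ and $C_\varepsilon$ is the Green function of $1-\Delta^\varepsilon$ on $\varepsilon\mathbb Z^3$. We write $\langle\cdot\rangle_{r}$ for its expectation, and $\langle\cdot\rangle_{r,h}$ when it is tilted by $e^{(h,\phi)}$. Set $G_r(x)=\langle\phi_0\phi_x\rangle_r$ and $\chi^\varepsilon_N(r)=\int G_r$.

**Proposition 2.1.** *Fix $r$ and $N$. As $\varepsilon\to0$, the stationary Langevin dynamics of $\nu^\varepsilon_{r,N}$ converges in law to the stationary solution of (1.1). Moments and Laplace transforms of smooth linear observables also converge.*

*Proof.* See [HM18, ZZ18] and [CGW22, Section 6.4]. Uniform integrability follows from the moment bounds of [GH21] and the Gaussian bound on Laplace transforms implied by the GHS inequality. ∎

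We use the FKG, Griffiths, GHS, and Lebowitz inequalities freely (see [FFS92]). In particular, $G_r$ is decreasing in $r$ and
$$0\le-\partial_rG_r\le G_r*G_r. \tag{2.1}$$
The other results that we need are collected below.

**Proposition 2.2.** *The following hold, with constants independent of $\varepsilon$, $N$, and $r\ge r_c$.*

1. *If any external field and any non-negative, possibly $x$-dependent, mass are added to $\nu^\varepsilon_{r,N}$, then the resulting covariance satisfies $0\le\langle\phi_x;\phi_y\rangle\le G_r(x-y)$.*
2. *For $k$ in the Brillouin zone, $0\le\hat G_r(k)\le\min(\chi^\varepsilon_N(r),3|k|^{-2})$.*
3. *There exist $s_0\ge1$ and an integrable function $p\ge0$ on $[s_0,\infty)$ such that $\chi^\varepsilon_N(r+\sigma)\le\sigma^{-1}+p(\sigma)$ for all $\sigma\ge s_0$.*
4. *For all smooth $f$, $\mathrm{Ent}(f^2)\le e^{C(1+\chi^\varepsilon_N(r))}\langle|\nabla f|_2^2\rangle_r$.*
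5. *For $g\in C^\infty_c(\mathbb R^3)$ there exist $c_g,C_g>0$ such that the continuum measure satisfies $\langle e^{c_g\phi(g)^4}\rangle_{r_c,N}\le C_g$ for all large $N$.*

*Proof.* Item 1 is the inequality of [DSS23], in the form given in [BD24a, Section 2], combined with the FKG and Griffiths inequalities. Item 2 is the infrared bound [FSS76].

Item 3 is [BD24a, Proposition 4.1]. The counterterm used there is defined on the torus and differs from ours by a uniformly bounded amount. We absorb this difference, and obtain uniformity in $r\ge r_c$, by monotonicity in $r$.

For item 4, the criterion of [BD24a, Section 2] bounds the inverse log-Sobolev constant by
$$\int_0^\infty\exp\Big(-2\int_0^t\Big(\frac1u-\frac{\chi^\varepsilon_N(r+1/u)}{u^2}\Big)du\Big)dt .$$
Use item 3 for $u\le1/s_0$, and $\chi_N^\varepsilon(r+1/u)\le\chi_N^\varepsilon(r)$ for $u>1/s_0$. Item 5 is [HS22, Theorem 1.1]. ∎

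### 2.2 The noisy field

Until the end of Section 5, we fix $r,N,X$ as in Theorem 1.2 and take $\varepsilon$ small enough that $\chi_N^\varepsilon(r)\le2X$. The constants $c,C$ never depend on $r,N,X,\varepsilon$.

We call a quantity *negligible*, and write $O(X^{-\infty})$, if for every $k$ it is bounded by $C_kX^{-k}$ once $\varepsilon\le\varepsilon_0(r,N,X)$. Such bounds are always uniform in the other parameters of the statement at hand.

Since $p$ is integrable, we can fix $s\ge s_0$ with $sp(s)\le\frac12$. Define $a=sG_{r+s}$.

**Lemma 2.3.** *There exists $\theta>0$ such that*
$$|a|_1\le\tfrac32,\qquad \hat a(k)\le3s|k|^{-2},\qquad |a|_2\le C,\qquad\int a(x)e^{\theta|x|}dx\le C.$$

*Proof.* The first two bounds are items 3 and 2 of Proposition 2.2. The third follows from them by Parseval's identity, as $|k|^{-4}$ is integrable at infinity in 3D. For the last, see Appendix A.1. ∎

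Let $\zeta$ be a standard Gaussian vector for $(\cdot,\cdot)$, independent of $\phi\sim\nu^\varepsilon_{r,N}$. The *noisy field* is
$$Y=\sqrt s\,\phi+\zeta,$$
and we denote its law by $\mu(dY)=e^{-U(Y)}dY$. Given $Y$, the field $\phi$ has law $\langle\cdot\rangle_{r+s,\sqrt sY}$. Therefore
$$\nabla U(Y)=Y-m(Y),\qquad m(Y)=\sqrt s\,\langle\phi\rangle_{r+s,\sqrt sY}.$$
The derivative $A(Y)$ of $m$ is $s$ times the conditional covariance of $\phi$. It is symmetric and, by Proposition 2.2(1),
$$0\le A(Y;x,y)\le a(x-y)\qquad\text{for every }Y. \tag{2.2}$$

For $b\in\mathbb R^\Lambda$, let $\mu_b\propto e^{(b,Y)}\mu$. Real numbers $b$ are identified with constant fields. Completing the square shows that $\mu_b$ is the law of $\sqrt s\phi+\zeta+b$ with $\phi\sim\langle\cdot\rangle_{r,\sqrt sb}$. By (2.2), $\mu_b$ satisfies the FKG inequality and is stochastically increasing in $b$. For $b\ge0$ it dominates the law of $Y+b$ under $\mu$. Proposition 2.2(1) gives
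$$0\le\mathrm{Cov}_{\mu_b}(Y_x,Y_y)\le\Gamma(x-y),\qquad\Gamma=\delta+sG_r,\qquad|\Gamma|_1\le CX. \tag{2.3}$$

**Lemma 2.4.** *The following estimates hold.*

1. *If $|\nabla_xF|\le g_x$ for all $x$, then $\mu_b\big(e^{t(F-\mu_bF)}\big)\le e^{2t^2(g,\Gamma*g)}$ for all $t\in\mathbb R$ and all $b$.*
2. *$\int\Gamma(x)e^{c|x|/X}dx\le CX$.*
3. *$\mathrm{Ent}_\mu(f^2)\le e^{CX}\mu(|\nabla f|_2^2)$. Moreover $W_2(\tilde\mu,\mu)^2\le e^{CX}H(\tilde\mu|\mu)$ for every probability measure $\tilde\mu$, where $H$ is the relative entropy and $W_2$ is the Wasserstein distance for $|\cdot|_2$.*

*Proof.* Item 1 is an argument in the style of Newman [N80]. By (2.3) for the fields $b+tg$, the centred Laplace transform of $(g,Y)$ is at most $e^{t^2(g,\Gamma*g)/2}$. The functions $F_\pm=\frac12((g,Y)\pm F)$ are increasing and sum to $(g,Y)$. By the FKG and Jensen inequalities, each of them obeys the same bound. Now apply the Cauchy–Schwarz inequality to $F=F_+-F_-$.

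Item 2 is proved in Appendix A.2. For item 3, note that $Y$ is a Lipschitz function of the independent pair $(\phi,\zeta)$. The log-Sobolev inequality then follows from Proposition 2.2(4), and it implies the transport inequality [OV00]. ∎

Finally, fix a smooth even function $\rho\ge0$ of compact support, normalised on the lattice so that $\int\rho=1$. We take its support so small that $\hat\rho(k)\ge\frac78$ whenever $|k|^2\le12s$. Our basic observables are
$$O(Y)=(\rho,Y),\qquad O_y=O\circ\tau_y.$$

## 3 Lower bound on the spectral gap

### 3.1 Dynamics of the noisy field

Let $W$ be a standard Brownian motion for $(\cdot,\cdot)$ and consider
$$dY(t)=\big(-Y(t)+m(Y(t))+b\big)dt+\sqrt2\,dW(t). \tag{3.1}$$
The semigroup $P^b_t$ of (3.1) is reversible for $\mu_b$, with Dirichlet form $\mu_b(|\nabla F|_2^2)$. We write $P_t=P^0_t$.

Since $A\ge0$ entrywise, solutions driven by the same noise are increasing in the initial condition and in $b$. The Jacobian $J_t(y,x)=\nabla_xY_y(t)$ solves $\dot J_t=(A(Y(t))-1)J_t$. Hence $0\le J_t\le e^{-t}e^{ta}$ entrywise, where $a$ acts by convolution, and $J_t$ has operator norm at most $e^{t/2}$. Duhamel's formula gives
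$$\nabla P^b_tF=e^{-t}P^b_t\nabla F+\int_0^te^{-t'}P^b_{t'}\big[A\nabla P^b_{t-t'}F\big]dt'. \tag{3.2}$$
Since $\nabla^2U\ge-\frac12$, we also have the reverse Poincaré inequality [BGL14, Section 4.7]
$$|\nabla P_1^bF|_2^2\le CP_1^b(F^2). \tag{3.3}$$

**Lemma 3.1.** *Let $F=\psi(O)$ with $\psi\in C^1$ and $0\le\psi'\le1$. For all $t\ge0$, $x\in\Lambda$, and $q\in[2,\infty]$,*
$$0\le\nabla_xP^b_tF\le Ce^{Ct-\theta|x|},\qquad \|\nabla_xP^b_tF\|_{L^q(\mu_b)}\le C\big(1+\|F-\mu_bF\|_{L^q(\mu_b)}\big).$$

*Proof.* The first bound follows from $0\le\nabla P_t^bF\le e^{ta}\rho$ and the exponential moment of $a$. For the second, insert $|(Au)_x|\le|a|_2|u|_2$ into (3.2). If $t-t'\le1$, then $|\nabla P^b_{t-t'}F|_2\le C$. Otherwise, apply (3.3) to $P^b_{t-t'-1}(F-\mu_bF)$ and use that $P^b$ is a contraction on $L^q(\mu_b)$ and $L^{q/2}(\mu_b)$. ∎

### 3.2 Exchanging the field for the noisy field

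Let $\lambda$ be the spectral gap of $P_t$. The next lemma follows [BD24a, CE22].

**Lemma 3.2.** *For all $f\in C^1_b$, $\mathrm{Var}_{\nu^\varepsilon_{r,N}}(f)\le C(1+\lambda^{-1})\langle|\nabla f|_2^2\rangle_r$.*

*Proof.* Let $\bar f(Y)=\mathbb E[f(\phi)|Y]$. Then $\nabla\bar f=\sqrt s\,\mathrm{Cov}(f,\phi|Y)$. Since $A$ has norm at most $\frac32$, we have $|\nabla\bar f|_2^2\le\frac32\mathrm{Var}(f|Y)$. Thus
$$\mathrm{Var}(f)=\mathbb E\,\mathrm{Var}(f|Y)+\mathrm{Var}_\mu(\bar f)\le\Big(1+\frac3{2\lambda}\Big)\mathbb E\,\mathrm{Var}(f|Y).$$

Take $W$ independent of $\phi$ and set $v(\sigma)=\mathbb E\,\mathrm{Var}(f\,|\,\sigma\phi+W(\sigma))$, so that $v(s)=\mathbb E\,\mathrm{Var}(f|Y)$. The conditional law in $v(\sigma)$ has mass $r+\sigma$. By the filtering equation and Proposition 2.2(1,3),
$$-v'(\sigma)=\mathbb E\,\big|\mathrm{Cov}(f,\phi\,|\,\sigma\phi+W(\sigma))\big|_2^2\le(\sigma^{-1}+p(\sigma))\,v(\sigma).$$
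Hence $sv(s)\le e^{\int p}\,\sigma v(\sigma)$ for $\sigma\ge s$. At fixed $\varepsilon$, the conditional potential has Hessian at least $\sigma-C(\varepsilon)$. The Brascamp–Lieb inequality therefore gives $\limsup_{\sigma\to\infty}\sigma v(\sigma)\le\langle|\nabla f|_2^2\rangle_r$. ∎

### 3.3 Proof of Theorem 1.2 assuming Proposition 3.3

**Proposition 3.3.** *Let $\tilde\mu$ be a probability measure with $H(\tilde\mu|\mu)\le\exp(X^{3/2})$, and let $t\in[2X^{11},6X^{11}]$. Then $\|P_tO\|_{L^2(\tilde\mu)}=O(X^{-\infty})$.*

*Proof.* See Section 5.3. ∎

We show that $\lambda\ge cX^{-11}$. We may assume $\lambda\le1$. Let $T=6X^{11}$, and define the response of the total field,
$$R_x(t)=\nabla_xP_t\Big(\int Y\Big)=\mathbb E\int J_t(y,x)\,dy\in[0,e^{t/2}].$$
It is a function of the initial condition, and $R_x(t)=R_0(t)\circ\tau_x$.

Choose $f$ with $\mu(|\nabla f|_2^2)=1$ whose spectral measure is supported in $[\lambda,2\lambda]$. For the stationary process,
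$$e^{-2\lambda T}\le\mu\big((\nabla f,\nabla P_Tf)\big)=\mathbb E\iint\nabla_xf(Y(0))\,J_T(y,x)\,\nabla_yf(Y(T))\,dx\,dy .$$
Since $J_T\ge0$, we may bound the product of the two gradients by half the sum of their squares. Time reversal preserves the law of the path and transposes $J_T$, so the two resulting terms are equal. Thus
$$e^{-2\lambda T}\le\int\mu\big((\nabla_xf)^2R_x(T)\big)dx=\tilde\mu(R_0(T)), \tag{3.4}$$
where $\tilde\mu$ is the probability measure defined by $\tilde\mu(F)=\int\mu\big((\nabla_xf)^2\,F\circ\tau_x\big)dx$.

By Bochner's identity and $\nabla^2U\ge-\frac12$, we have $\int\mu(|\nabla\nabla_xf|_2^2)dx\le2\lambda+\frac12\le3$. Convexity of the entropy and Lemma 2.4(3) give
$$H(\tilde\mu|\mu)\le\int\mathrm{Ent}_\mu\big((\nabla_xf)^2\big)dx\le3e^{CX}.$$
Therefore Proposition 3.3 applies to $\tilde\mu P_t$, for every $t\ge0$, and to all translates of these measures.

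By (3.2),
$$R_0(T)=e^{-T}+\int_0^Te^{-t}P_t\big[(AR(T-t))_0\big]dt .$$
The range $t\ge T/2$ contributes at most $e^{-T/4}$. For $t\le T/2$, we use $\int Y=\int O_y\,dy$ to write
$$(AR(T-t))_0=\int(A\nabla P_{T-t}O_y)_0\,dy .$$
By Lemma 3.1 the integrand is at most $Ce^{CT-\theta|y|}$, so the region $|y|>T^2$ is negligible. For $|y|\le T^2$, (3.3) and Proposition 3.3 give
$$\tilde\mu P_t\big[(A\nabla P_{T-t}O_y)_0\big]\le C\|P_{T-t-1}O_y\|_{L^2(\tilde\mu P_{t+1})}=O(X^{-\infty}).$$
This region has volume polynomial in $X$. Hence $\tilde\mu(R_0(T))\le\frac12$ if $X_0$ is large, and (3.4) gives $\lambda\ge cX^{-11}$.

By Lemma 3.2, for all sufficiently small $\varepsilon$,
$$\mathrm{Var}_{\nu^\varepsilon_{r,N}}(f)\le CX^{11}\langle|\nabla f|_2^2\rangle_r. \tag{3.5}$$
So the stationary Langevin dynamics of $\nu^\varepsilon_{r,N}$ satisfies
$$\mathrm{Cov}\big(F(\Phi(0)),F(\Phi(t))\big)\le e^{-cX^{-11}t}\,\mathrm{Var}(F).$$
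For bounded continuous $F$, this inequality passes to the limit $\varepsilon\to0$ by Proposition 2.1. Such functions are dense in $L^2(\nu_{r,N})$, which proves Theorem 1.2. ∎

## 4 Relaxation in equilibrium

In this section $b$ is constant, so $\mu_b$ is translation invariant. All norms $\|\cdot\|_q$ are taken with $Y\sim\mu_b$. Set
$$\ell=\lfloor\tfrac12X(\log X)^2\rfloor\le\tfrac N2,\qquad w(x)=(1+|x|/X)^2,\qquad F_t=P^b_tO-\mu_bO .$$

**Proposition 4.1.** *Uniformly in $b\in\mathbb R$ and $t\ge X^7$, $\|F_t\|_2=O(X^{-\infty})$.*

*Proof.* See Section 4.2. ∎

### 4.1 The cost of a translation

**Lemma 4.2.** *Let $F$ be $C^1$ and Lipschitz, let $D_F=|w\nabla F|_2$, and let $z=\ell e_1$. Then*
$$\|F-F\circ\tau_z\|_2\le C\ell X^{17/8}\|D_F\|_2+O(X^{-\infty})\|D_F\|_4+\varepsilon\,C(N,X)\,\mathrm{Lip}(F).$$

For a smooth field one would differentiate along the translation. Since $Y$ is as rough as white noise, we first average over its small scales.

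*Proof.* **Step 1: convexity of the small scales.** Let $Z=\rho*Y+\zeta'$, where $\zeta'$ is an independent standard Gaussian vector. Given $Z$, the law of $Y$ has a potential with Hessian
$$\mathcal H(Y)=1-A(Y)+\rho*\rho .$$
By (2.2), $|A-\frac12a|\le\frac12a$ entrywise. Hence $A-\frac12a$ has operator norm at most $\frac34$.

We also have $\frac12\hat a-\hat\rho^2\le\frac18$. Indeed, if $|k|^2\le12s$, then $\frac12\hat a\le\frac34$ and $\hat\rho\ge\frac78$. Otherwise $\hat a\le\frac14$. Therefore
$$\mathcal H\ge1-\tfrac34-\tfrac18=\tfrac18 .$$

Since $|w(x)/w(y)-1|\le3(1+|x-y|)^2/X$, Lemma 2.3 shows that $w\mathcal Hw^{-1}-\mathcal H$ has norm at most $C/X$. Thus, for $X_0$ large,
$$(wu,w\mathcal Hu)\ge\tfrac1{16}|wu|_2^2\qquad\text{for all }u\in\mathbb R^\Lambda. \tag{4.1}$$

**Step 2: the averaged observable.** Let $\bar F(Z)=\mathbb E[F(Y)|Z]$. By Step 1 and the Brascamp–Lieb inequality,
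$$\|F(Y)-\bar F(Z)\|_2\le C\|D_F\|_2. \tag{4.2}$$
Let $\tilde P_t$ be the Langevin semigroup of the conditional law. By (4.1), its transposed Jacobian contracts the norm $|w\cdot|_2$ at rate $\frac1{16}$. Moreover, as in [HSj94],
$$\nabla\bar F=\rho*\mathrm{Cov}(F,Y|Z),\qquad\mathrm{Cov}(F,Y|Z)=\int_0^\infty\mathbb E[\nabla\tilde P_tF\,|\,Z]\,dt .$$
It follows that
$$|w\nabla\bar F(Z)|_2\le C\,\mathbb E[D_F|Z]. \tag{4.3}$$
The Hessian of $\bar F$ is a third cumulant of $F$ and two linear functions under a uniformly log-concave measure. Its operator norm is therefore at most $C\,\mathrm{Lip}(F)$, for every value of $Z$.

**Step 3: translating one lattice step at a time.** Let $\tau=\tau_{\varepsilon e_1}$, $n=\ell/\varepsilon$, and $Z^j=\rho*\tau^jY+\zeta'$. By translation invariance, the law of $(\tau^jY,Z^j,Z^{j+1})$ does not depend on $j$. Hence
$$\|F-F\circ\tau_z\|_2\le2\|F(Y)-\bar F(Z)\|_2+n\|\bar F(Z^1)-\bar F(Z^0)\|_2 .$$
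We have $Z^1-Z^0=\varepsilon V$, where $V=\varepsilon^{-1}(\tau\rho-\rho)*Y$. Each $V_x$ is centred, and is the pairing of $Y$ with a bounded function of bounded support. By Lemma 2.4(1), $\|V_x\|_q\le C_q\sqrt X$. Taylor's formula now gives
$$n\|\bar F(Z^1)-\bar F(Z^0)\|_2\le\ell\,\|(\nabla\bar F(Z),V)\|_2+\varepsilon\,C(N,X)\,\mathrm{Lip}(F).$$

Let $\Xi=|w^{-1}V|_2$. Since $\int w^{-2}\le CX^3$, we have $\|\Xi\|_q\le C_qX^2$ for every $q<\infty$. In particular, $\|\Xi\mathbf 1_{\Xi>X^{17/8}}\|_4$ is negligible. We bound $|(\nabla\bar F,V)|\le|w\nabla\bar F|_2\,\Xi$ and split according to whether $\Xi\le X^{17/8}$. The lemma follows from (4.2) and (4.3). ∎

### 4.2 Proof of Proposition 4.1

Let $K(t)=\|F_t\|_2^2$ and $E(t)=\mu_b(|\nabla F_t|_2^2)$. Then $K'=-2E$ and $K(0)\le CX$. Monotonicity gives two estimates that are uniform in time.

First, correlations do not spread. Since $\nabla F_t\ge0$,
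$$\frac d{dt}\mu_b(F_t\cdot F_t\circ\tau_z)=-2\mu_b\big((\nabla F_t,\nabla(F_t\circ\tau_z))\big)\le0 .$$
At $t=0$ and $z=\ell e_1$, this correlation is negligible by (2.3) and Lemma 2.4(2). Therefore
$$2K(t)\le\|F_t-F_t\circ\tau_z\|_2^2+O(X^{-\infty}). \tag{4.4}$$

Second, $F_t$ depends very little on distant sites. We have $\frac d{dt}\mathrm{Cov}(Y_x,F_t)=-\mu_b(\nabla_xF_t)$ and $\mathrm{Cov}(Y_x,F_t)\ge0$. By (3.2), $\mu_b(\nabla_xF_{t+t'})\ge e^{-t'}\mu_b(\nabla_xF_t)$. Hence
$$\mu_b(\nabla_xF_t)\le\int_0^\infty\mu_b(\nabla_xF_{t+t'})\,dt'\le(\Gamma*\rho)(x)\le CXe^{-c|x|/X}.$$
Lemmas 3.1 and 2.4(1) give $\|\nabla_xF_t\|_q\le C_q\sqrt X$. Interpolating between these bounds, we get $\|\nabla_xF_t\|_4\le CXe^{-c|x|/X}$. Splitting the integral that defines $D_{F_t}$ at $|x|=\ell$, we obtain
$$\|D_{F_t}\|_2^2\le C(\log X)^8E(t)+O(X^{-\infty}),\qquad\|D_{F_t}\|_4\le X^C. \tag{4.5}$$

For $t\le X^7$ we have $\mathrm{Lip}(F_t)\le Ce^{X^7}$, so the last term in Lemma 4.2 is negligible once $\varepsilon$ is small. Combining that lemma with (4.4) and (4.5) gives, for $X_0$ large,
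$$K(t)\le X^{13/2}E(t)+O(X^{-\infty})=-\tfrac12X^{13/2}K'(t)+O(X^{-\infty}).$$
By Grönwall's lemma, $K(X^7)\le CXe^{-2\sqrt X}+O(X^{-\infty})$. Since $K$ is decreasing, this finishes the proof. ∎

## 5 Relaxation out of equilibrium

Fix an odd $C^1$ function $\psi$ with $0\le\psi'\le1$ and $|\psi|\le3X$, such that $\psi(u)=u$ on $[-2X,2X]$. Let $F=\psi(O)$. By Lemma 3.1,
$$\sup_Y\nabla_xP_tF\le CX,\qquad\int\sup_Y\nabla_xP_tF\,dx\le CX(1+t)^3. \tag{5.1}$$
Thus an error in the initial condition is amplified at most polynomially in time.

### 5.1 Switching off an external field

Set $\kappa=X^{-3}$ and $T_1=X^7$.

**Lemma 5.1.** *Uniformly over constants $b$, we have $\mu_{b+\kappa}P^b_{T_1}O-\mu_bO\le O(X^{-\infty})$.*

*Proof.* The measures $\mu_{b+\kappa}$ and $\mu_b$ are far apart in large volumes, so we first localise the change of field. Let $Q=\{|x|\le\ell\}$ and $b'=b+\kappa\mathbf 1_{Q^c}$. Let $I=P^{b'}_{T_1}O-\mu_bO$. Since $b'\ge b$, the quantity to be bounded is at most
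$$\mu_{b+\kappa}(I)\le\Big\|\frac{d\mu_{b+\kappa}}{d\mu_{b'}}\Big\|_{L^2(\mu_{b'})}\|I\|_{L^2(\mu_{b'})}.$$
The density is proportional to $e^{\kappa(\mathbf 1_Q,Y)}$. By Lemma 2.4(1) and Jensen's inequality, its norm is at most $\exp(C\kappa^2\ell^3X)\le C$.

Couple $Y'\sim\mu_{b'}$ and $Y\sim\mu_b$ so that $Y'\ge Y$. With $F_t$ as in Section 4, the difference $S=I(Y')-F_{T_1}(Y)$ is non-negative. By invariance, (2.3), and Lemma 2.4(2),
$$\mathbb ES=\mu_{b'}O-\mu_bO\le\kappa\,(\rho,\Gamma*\mathbf 1_{Q^c})=O(X^{-\infty}).$$
Lemma 2.4(1) gives $\|S\|_3\le C\sqrt X$, so $\|S\|_2$ is negligible. By Proposition 4.1, $\|I(Y')\|_2$ is negligible as well. ∎

**Lemma 5.2.** *Uniformly in $t\in[X^{11},6X^{11}]$, we have $\mu_XP_tF\le O(X^{-\infty})$.*

*Proof.* Let $n=X^4$, so that $n\kappa=X$ and $nT_1=X^{11}$. For $0\le j\le n$, define the increasing functions $F^j=P_{t-(n-j)T_1}F$. By monotonicity in the field,
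$$\mu_{(j+1)\kappa}F^{j+1}=\mu_{(j+1)\kappa}P_{T_1}F^j\le\mu_{(j+1)\kappa}P^{j\kappa}_{T_1}F^j .$$
The measure $\mu_{(j+1)\kappa}P^{j\kappa}_{T_1}$ dominates $\mu_{j\kappa}$, and both are translation invariant. By Lemma 5.1, in an ordered coupling of these measures the expected difference at each site is negligible. Hence (5.1) gives
$$\mu_{(j+1)\kappa}F^{j+1}\le\mu_{j\kappa}F^j+O(X^{-\infty}).$$
Sum over $j<n$, and use that $\mu F^0=\mu F=0$. ∎

### 5.2 Large fields

We now show that an initial condition with controlled entropy soon comes within distance $X$ of a stationary solution. This uses the quartic confinement, through the next lemma.

**Lemma 5.3.** *Let $Y\sim\mu$ and define*
$$\Theta_x=\sup_{B\ge X}\Big(m_x(Y+B)-m_x(Y)-\tfrac B{10}\Big)_+ ,$$
*where $B$ ranges over constants. Then $\|\Theta_x\|_2=O(X^{-\infty})$.*

*Proof.* Let $M_B=m_x(Y+B)-m_x(Y)$. We first show that $\mathbb EM_B\le B/40$ for all $B$ larger than a constant.

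Choose $g\in C_c^\infty$ with $0\le g\le1$, equal to $1$ on a ball so large that $\rho\le Cg$ and that $a*(1-g)\le\frac1{80}$ on the support of $\rho$. Note that $\mu(m)=0$ and $\mu_b(m)=\sqrt s\langle\phi\rangle_{r,\sqrt sb}$. Let $h=\sqrt sB$. By translation invariance, (2.2), and stochastic domination,
$$\mathbb EM_B\le\frac B{80}+\mathbb E\big(\rho,m(Y+Bg)\big)\le\frac B{80}+\mu_{Bg}\big((\rho,m)\big)\le\frac B{80}+C\langle(g,\phi)\rangle_{r,hg}.$$
By Griffiths' inequality and convexity,
$$h\langle(g,\phi)\rangle_{r,hg}\le\log\langle e^{2h(g,\phi)}\rangle_{r_c}.$$
By Propositions 2.1 and 2.2(5), the limit of the right-hand side as $\varepsilon\to0$ is at most $C(1+h^{4/3})$. Hence $h^{-1}\langle(g,\phi)\rangle_{r,hg}$ is as small as we wish at some constant $h=h_0$, once $\varepsilon$ is small. By the GHS inequality, this ratio is decreasing in $h$. This proves the claim.

Let $B_j=2^jX$. Since $M_B$ is increasing in $B$,
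$$\Theta_x\le\sum_{j\ge0}\Big(M_{B_{j+1}}-\mathbb EM_{B_{j+1}}-\frac{B_j}{20}\Big)_+ .$$
We have $|\nabla_yM_B|\le a(x-y)$ and $(a,\Gamma*a)\le CX$. By Lemma 2.4(1), the $j$-th term has $L^2$ norm at most $C\sqrt Xe^{-c4^jX}$. ∎

**Lemma 5.4.** *Let $\tilde\mu$ be as in Proposition 3.3. There is a coupling of solutions $\tilde Y$ and $Y$ of (3.1), with $b=0$ and initial laws $\tilde\mu$ and $\mu$, such that for $t\ge X^2$,*
$$\tilde Y(t)=Y(t)+\bar v(t)+e(t),\qquad|\bar v(t)|_\infty\le X,$$
*and $\|(g,|e(t)|)\|_2\le(|g|_1+|g|_2)\,O(X^{-\infty})$ for every deterministic $g\ge0$.*

*Proof.* By Lemma 2.4(3), we can couple the initial conditions so that $u=\tilde Y(0)-Y(0)$ satisfies $\||u|_2\|_2\le\exp(X^{3/2})$. Drive both solutions with the same noise. Then $\tilde Y(t)-Y(t)=e^{-t}u+v(t)$, where
$$v(t)=\int_0^te^{-(t-t')}\big(m(\tilde Y(t'))-m(Y(t'))\big)dt' .$$

Fix a time $t$ and a site $x$. For every $B>X$, (2.2) gives
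$$m_x(\tilde Y)-m_x(Y)\le\frac B{10}+\Theta_x+\big(a*(v-B)_+\big)_x+Ce^{-t}|u|_2 ,$$
where $\Theta_x$ is evaluated at $Y(t)$. We have $(v-B)_+\le(v-X)_+^2/(4(B-X))$. Optimising over $B$ yields
$$m_x(\tilde Y)-m_x(Y)\le\frac X{10}+\Theta_x+\Big(\tfrac1{10}\,a*(v-X)_+^2\Big)_x^{1/2}+Ce^{-t}|u|_2 .$$

Let $y(t)=\max_x\|(v_x(t)-X)_+\|_2$, which is finite because $m$ is Lipschitz. Since $(\frac1{10}|a|_1)^{1/2}\le\frac12$ and $Y$ is stationary,
$$y(t)\le\int_0^te^{-(t-t')}\Big(\|\Theta_0\|_2+\tfrac12y(t')+Ce^{X^{3/2}-t'}\Big)dt' .$$
By Grönwall's lemma, $y(t)\le2\|\Theta_0\|_2+Ce^{X^{3/2}-t/2}$, which is negligible for $t\ge X^2$. By symmetry, the same estimate holds for $-v$. Take $\bar v$ to be $v$ truncated to $[-X,X]$, and $e=e^{-t}u+v-\bar v$. ∎

### 5.3 Proof of Proposition 3.3

We use the coupling of Lemma 5.4. Since
$$|(O-F)(\tilde Y(t))|\le\big(|O(Y(t))|-X\big)_++(\rho,|e(t)|),$$
Lemmas 2.4(1) and 5.4 show that $\|P_t(O-F)\|_{L^2(\tilde\mu)}$ is negligible. As $|F|\le3X$, it remains to prove that $\tilde\mu|P_tF|$ is negligible.

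Let $t_0=X^2$ and $\hat F=P_{t-t_0}F$. This function is odd and increasing, and $\tilde\mu|P_tF|\le\mathbb E|\hat F(\tilde Y(t_0))|$. By (5.1) and Lemma 5.4, we may replace $\tilde Y(t_0)$ by $Y+\bar v$ at negligible cost, where $Y=Y(t_0)\sim\mu$ and $\bar v=\bar v(t_0)$. Both $Y$ and $Y+\bar v$ lie between $Y-X$ and $Y+X$. Hence
$$\mathbb E|\hat F(Y+\bar v)|\le\mu|\hat F|+\mathbb E\big[\hat F(Y+X)-\hat F(Y-X)\big]\le\mu|\hat F|+2\mu_X\hat F .$$
The first term is negligible by Proposition 4.1, because $\|O-F\|_{L^2(\mu)}$ is negligible. The second is controlled by Lemma 5.2. ∎

## 6 Approach to the critical point

It remains to express $X$ in terms of $r-r_c$. The tools here are classical, but we need estimates that are uniform in $\varepsilon$ and hold on every torus.

**Lemma 6.1.** *For all $r$, $\chi_N(r)\le\chi_{2N}(r)$.*

*Proof.* We work on the lattice, double one side of a rectangular torus at a time, and use duplicated variables. A field on the doubled torus is a pair $(\phi,\phi')$ of fields on the original one, in which the bonds across one plane join $\phi$ to $\phi'$. We compare its law with that of two independent copies.

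Let $u=(\phi+\phi')/\sqrt2$ and $v=(\phi-\phi')/\sqrt2$. In both systems the susceptibility equals $\int\langle u_0u_x\rangle dx$. Given the pointwise absolute values $(|u|,|v|)$, the signs of $u$ and $v$ form independent Ising models. Their couplings are proportional to $|u_xu_y|$ and $|v_xv_y|$. The only difference between the two systems is that, on the doubled torus, the couplings of $v$ across the plane change sign.

Thus the law of $(|u|,|v|)$ on the doubled torus is its law for independent copies, reweighted by a ratio of Ising partition functions. This ratio is the probability, in the random cluster representation of the signs of $v$, that no open cycle crosses the plane an odd number of times. It is a decreasing function of $|v|$. On the other hand, the conditional expectation of $u_0u_x$ is an increasing function of $|u|$.

For independent copies, $(|u|,-|v|)$ satisfies the FKG lattice condition. Indeed, each Ising partition function is log-supermodular by Griffiths' inequalities, and the only interaction between $u$ and $v$ is the factor $\exp(-\frac34\int u^2v^2)$. Hence the reweighting increases $\langle u_0u_x\rangle$. ∎

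**Lemma 6.2.** *For $r\in(r_c,r_c+1]$, we have $(r-r_c)^{-1}\le\chi(r)\le C(r-r_c)^{-2}$.*

*Proof.* By (2.1), $\chi_N(r)^{-1}\le\chi_N(r')^{-1}+r-r'$ for $r'<r_c$. Letting $N\to\infty$ and then $r'\uparrow r_c$ gives the lower bound.

For the upper bound we use the inequality of Aizenman and Graham [AG83]. It states that the fourth cumulant of a zero-field Ising ferromagnet satisfies
$$-U_4(1,2,3,4)\le C\sum_{i,j}J_{ij}\langle\sigma_1\sigma_2;\sigma_i\sigma_j\rangle\langle\sigma_3\sigma_j\rangle\langle\sigma_4\sigma_j\rangle+C\sum_{j=1,2}\langle\sigma_1\sigma_2\rangle\langle\sigma_3\sigma_j\rangle\langle\sigma_4\sigma_j\rangle,$$
with a universal constant $C$.

Apply this to the Griffiths–Simon approximation [SG73] of $\nu^\varepsilon_{r,N}$. There, $\phi_x$ is $\alpha n^{-3/4}$ times the sum of a block of $n$ Ising spins, with $\alpha^{-4}=3\varepsilon^3$. The couplings inside a block are $(1+o(1))/n$. If $\sigma_j$ lies in the block at $y$, then $\langle\phi_x\sigma_j\rangle=\alpha^{-1}n^{-1/4}\langle\phi_x\phi_y\rangle$. Sum over the four blocks and let $n\to\infty$. The second sum and the bonds between different blocks contribute $O(n^{-1/2})$, and the bonds inside blocks give
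$$-U_4(x_1,x_2,x_3,x_4)\le C\int\langle\phi_{x_1}\phi_{x_2};\phi_y^2\rangle_r\,G_r(x_3-y)\,G_r(x_4-y)\,dy ,$$
where $U_4$ is now the fourth cumulant of $\phi$.

Write $\bar\chi=\chi^\varepsilon_N(r)$. It follows that
$$-\partial_r\bar\chi=\frac12\iint\langle\phi_0\phi_x;\phi_y^2\rangle_r\,dx\,dy=\bar\chi^2+\frac12\iint U_4(0,x,y,y)\,dx\,dy\ge\bar\chi^2-C|G_r|_2^2\,(-\partial_r\bar\chi).$$
By Proposition 2.2(2), $|G_r|_2^2\le\bar\chi^2N^{-3}+C\bar\chi^{1/2}$. Therefore $\partial_r\bar\chi^{-1/2}\ge c$ whenever $1\le\bar\chi\le N^2$.

Let $r'=(r+r_c)/2$. Since $\chi(r')<\infty$, we have $\bar\chi\le N^2$ on $[r',r]$ for $N$ large and $\varepsilon$ small. If $\chi^\varepsilon_N(r)\ge1$, integrating over $[r',r]$ gives $\chi_N^\varepsilon(r)\le C(r-r_c)^{-2}$, and otherwise this bound is trivial. Let $\varepsilon\to0$ and use Lemma 6.1 to cover all $N$. ∎

*Proof of Theorem 1.1.* By Lemma 6.2, we may apply Theorem 1.2 with an integer $X\ge X_0$ of order $(r-r_c)^{-2}$. The condition $N\ge X(\log X)^2$ holds when $N\ge C(r-r_c)^{-3}$. This gives the lower bound.

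On the lattice, $N^{-3/2}\int\phi$ has variance $\chi_N^\varepsilon(r)$ and Dirichlet form $1$. By Jensen's inequality for its spectral measure, its autocovariance at time $t$ is at least $\chi^\varepsilon_N(r)e^{-t/\chi^\varepsilon_N(r)}$. Letting $\varepsilon\to0$ gives $\lambda_{r,N}\le\chi_N(r)^{-1}$. The upper bound now follows from Lemmas 6.1 and 6.2. ∎

*Proof of Corollary 1.4.* Apply (3.5) to $F$, with $X$ as in the preceding proof. Since $F$ and $\|\nabla F\|_{L^2}^2$ are bounded continuous cylinder functions, we may let $\varepsilon\to0$ and then $N\to\infty$. ∎

## Appendix A Decay of correlations

### A.1 The exponential moment in Lemma 2.3

For $\theta\in(0,1]$ and $\sigma\ge s$, define
$$\Delta(\sigma)=\int G_{r+\sigma}(x)\big(\cosh(\theta|x_1|)-1\big)dx,$$
where $|x_1|$ is the distance to $0$ on the circle. Write $\bar\chi=\chi^\varepsilon_N(r+\sigma)$.

For independent symmetric real random variables, the expectation of $\cosh$ of the sum is the product of the expectations. Projecting onto the circle can only decrease distances. Hence (2.1) gives
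$$-\Delta'\le(\bar\chi+\Delta)^2-\bar\chi^2 .$$
By Proposition 2.2(3), the function $y=\sigma^2\Delta$ therefore satisfies
$$-y'\le2p\,y+\sigma^{-2}y^2 .$$

As $\sigma\to\infty$ with $\varepsilon$ and $N$ fixed, $G_{r+\sigma}(x)\sim\varepsilon^{-5}\sigma^{-2}$ at the neighbours of $0$, and $G_{r+\sigma}(x)=O(\sigma^{-3})$ at more distant sites. Thus $y(\infty)=2\varepsilon^{-2}(\cosh(\theta\varepsilon)-1)\le2\theta^2$. If $y\le1$ on $[\sigma,\infty)$, then
$$y(\sigma)\le2\theta^2\exp\Big(\int_s^\infty\big(2p(\sigma')+\sigma'^{-2}\big)d\sigma'\Big).$$
Choose $\theta$ so that the right-hand side is at most $\frac12$. By continuity, $y(s)\le\frac12$. The same bound holds in each coordinate direction, and the claim follows after halving $\theta$. ∎

### A.2 Proof of Lemma 2.4(2)

We derive a version of Simon's inequality [S80] for the noisy field. Let $S=\{|x|\le L\}$ and $\Psi=\mathbb E[Y_0\,|\,Y_{S^c}]$ under $\mu$.

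Given $Y_{S^c}$, the field $\phi$ has mass $r+s\mathbf 1_{S^c}$ and an external field. By Proposition 2.2(1), the conditional covariance of $Y_S$ is therefore bounded by $\Gamma$. For $z\notin S$, the function $\int_Sa(z-y)Y_y\,dy-m_z(Y)$ is increasing in $Y_S$. The FKG inequality for the conditional law gives
$$\nabla_z\Psi=\mathrm{Cov}(Y_0,m_z\,|\,Y_{S^c})\le k_L(z),\qquad k_L(z)=\mathbf 1_{z\notin S}\int_S\Gamma(y)\,a(z-y)\,dy .$$
So $(k_L,Y)-\Psi$ is increasing. A second application of the FKG inequality yields, for $x\notin S$,
$$\Gamma(x)=\mathrm{Cov}(\Psi,Y_x)\le(k_L*\Gamma)(x). \tag{A.1}$$

Let $L_0=C_0X$. The set of $L$ with $|y|\le L<|z|$ has length at most $|z-y|$. By Lemma 2.3, for $C_0$ large,
$$\frac1{L_0}\int_0^{L_0}\!\!\int k_L(z)e^{|z|/L_0}dz\,dL\le\frac e{L_0}|\Gamma|_1\int a(x)|x|e^{|x|/L_0}dx\le\frac12 .$$
Choose $L\le L_0$ for which $\int k_L(z)e^{|z|/L_0}dz\le\frac12$. Then (A.1) gives
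$$\int\Gamma(x)e^{|x|/L_0}dx\le e|\Gamma|_1+\frac12\int\Gamma(x)e^{|x|/L_0}dx ,$$
and the claim follows from (2.3). ∎

## References

[AG83] M. Aizenman and R. Graham. On the renormalized coupling constant and the susceptibility in $\phi^4_4$ field theory and the Ising model in four dimensions. *Nucl. Phys. B* 225 (1983).

[BB20] R. Bauerschmidt and T. Bodineau. Spectral gap critical exponent for Glauber dynamics of hierarchical spin models. *Comm. Math. Phys.* 373 (2020).

[BB21] R. Bauerschmidt and T. Bodineau. Log-Sobolev inequality for the continuum sine-Gordon model. *Comm. Pure Appl. Math.* 74 (2021).

[BBD24] R. Bauerschmidt, T. Bodineau, and B. Dagallier. Stochastic dynamics and the Polchinski equation: an introduction. *Probab. Surv.* 21 (2024).

[BD24a] R. Bauerschmidt and B. Dagallier. Log-Sobolev inequality for the $\varphi^4_2$ and $\varphi^4_3$ measures. *Comm. Pure Appl. Math.* 77 (2024). arXiv:2202.02295.

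[BD24b] R. Bauerschmidt and B. Dagallier. Log-Sobolev inequality for near critical Ising models. *Comm. Pure Appl. Math.* 77 (2024).

[BFS83] D. Brydges, J. Fröhlich, and A. Sokal. A new proof of the existence and nontriviality of the continuum $\varphi^4_2$ and $\varphi^4_3$ quantum field theories. *Comm. Math. Phys.* 91 (1983).

[BGL14] D. Bakry, I. Gentil, and M. Ledoux. *Analysis and Geometry of Markov Diffusion Operators.* Springer, 2014.

[CE22] Y. Chen and R. Eldan. Localization schemes: a framework for proving mixing bounds for Markov chains. *FOCS* (2022).

[CGW22] A. Chandra, T. S. Gunaratnam, and H. Weber. Phase transitions for $\phi^4_3$. *Comm. Math. Phys.* 392 (2022). arXiv:2006.15933.

[CH78] R. Casten and C. Holland. Instability results for reaction diffusion equations with Neumann boundary conditions. *J. Differential Equations* 27 (1978).

[DSS23] J. Ding, J. Song, and R. Sun. A new correlation inequality for Ising models with external fields. *Probab. Theory Related Fields* 186 (2023).

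[FFS92] R. Fernández, J. Fröhlich, and A. Sokal. *Random Walks, Critical Phenomena, and Triviality in Quantum Field Theory.* Springer, 1992.

[FSS76] J. Fröhlich, B. Simon, and T. Spencer. Infrared bounds, phase transitions and continuous symmetry breaking. *Comm. Math. Phys.* 50 (1976).

[GH21] M. Gubinelli and M. Hofmanová. A PDE construction of the Euclidean $\Phi^4_3$ quantum field theory. *Comm. Math. Phys.* 384 (2021).

[GJ73] J. Glimm and A. Jaffe. Positivity of the $\phi^4_3$ Hamiltonian. *Fortschr. Phys.* 21 (1973).

[GPPS25] T. S. Gunaratnam, C. Panagiotis, R. Panis, and F. Severo. The supercritical phase of the $\varphi^4$ model is well behaved. arXiv:2501.05353.

[H14] M. Hairer. A theory of regularity structures. *Invent. Math.* 198 (2014).

[HH77] P. Hohenberg and B. Halperin. Theory of dynamic critical phenomena. *Rev. Mod. Phys.* 49 (1977).

[HM18] M. Hairer and K. Matetski. Discretisations of rough stochastic PDEs. *Ann. Probab.* 46 (2018).

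[Ho85] R. Holley. Possible rates of convergence in finite range, attractive spin systems. *Contemp. Math.* 41 (1985).

[HS22] M. Hairer and R. Steele. The $\Phi^4_3$ measure has sub-Gaussian tails. *J. Stat. Phys.* 186 (2022). arXiv:2102.11685.

[HSc22] M. Hairer and P. Schönbauer. The support of singular stochastic partial differential equations. *Forum Math. Pi* 10 (2022).

[HSj94] B. Helffer and J. Sjöstrand. On the correlation for Kac-like models in the convex case. *J. Stat. Phys.* 74 (1994).

[Hu24] H. Hu. Polynomial rate of relaxation for the Glauber dynamics of infinite-volume critical Ising model. arXiv:2410.23974.

[LS12] E. Lubetzky and A. Sly. Critical Ising on the square lattice mixes in polynomial time. *Comm. Math. Phys.* 313 (2012).

[M79] H. Matano. Asymptotic behavior and stability of solutions of semilinear diffusion equations. *Publ. RIMS* 15 (1979).

[MW17] J.-C. Mourrat and H. Weber. The dynamic $\Phi^4_3$ model comes down from infinity. *Comm. Math. Phys.* 356 (2017).

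[N80] C. Newman. Normal fluctuations and the FKG inequalities. *Comm. Math. Phys.* 74 (1980).

[OV00] F. Otto and C. Villani. Generalization of an inequality by Talagrand and links with the logarithmic Sobolev inequality. *J. Funct. Anal.* 173 (2000).

[S80] B. Simon. Correlation inequalities and the decay of correlations in ferromagnets. *Comm. Math. Phys.* 77 (1980).

[SG73] B. Simon and R. Griffiths. The $(\phi^4)_2$ field theory as a classical Ising model. *Comm. Math. Phys.* 33 (1973).

[ZZ18] R. Zhu and X. Zhu. Lattice approximation to the dynamical $\Phi^4_3$ model. *Ann. Probab.* 46 (2018).
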